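# Martin boundary of a killed random walk on a simply connected planar domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Martin compactification of a random walk on $\mathbb Z^2$ with bounded jumps and nonzero drift, killed outside an arbitrary simply connected domain. No convexity or regularity of the domain is assumed. The compactification does not depend on the walk: a sequence of points converges if and only if the shortest paths leading to them converge. Each end of the domain contributes either one point or a closed interval of directions, and every boundary point is minimal. If the killing is replaced by an arbitrary inhomogeneous reflection, at most two new minimal harmonic functions appear in each end. The method combines an approximate convexity of level sets with an energy estimate.

## 1. Introduction

The Martin compactification goes back to Martin [17] and, for Markov chains, to Doob [4] and Hunt [9]. Let $p$ be an irreducible substochastic kernel on a countable set $E$ with finite Green function $G=\sum_n p^n$, and fix $o\in E$. A sequence $z_n$ leaving every finite set converges in this compactification when the kernels
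$$K(\cdot,z_n)=G(\cdot,z_n)/G(o,z_n)$$
converge pointwise; see Woess [21], Chapter IV. For a homogeneous walk on $\mathbb Z^d$ with drift, Ney and Spitzer [19] showed that this happens exactly when $z_n/|z_n|$ converges. We solve the same problem for a planar walk killed outside any simply connected domain.

For killed walks with drift, the published results that we know of concern convex cones. Ignatiouk-Robert [10] treated half-spaces. Ignatiouk-Robert and Loree [15] obtained the full compactification of the quadrant, and their paper is our starting point. Orthants were studied in [11], planar convex cones by Duraj [6], and convex cones with $C^1$ boundary in [13]. The identifications of the boundary in these works rely on translations that map the domain into itself, and a general domain has none.

Centered walks behave differently: in convex cones [7] and Lipschitz domains [18] they have a single positive harmonic function. Reflected walks have been analyzed for homogeneous reflection rules, by Kurkova and Malyshev [16] and in [12, 14].

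The program behind [15] is to read the Martin boundary off the optimal trajectories of the process. Identifications of the Martin boundary with a geometric one are known under negative curvature (Ancona [1]) and for transient planar triangulations [2]. We prove such an identification for flat planar domains, where the relevant trajectories are the shortest paths.

The main idea is that the trajectories belonging to two harmonic functions enclose a region free of obstacles. A twisted walk started in this region behaves as in the whole plane until it meets one of the trajectories. This forces the superlevel sets of the Green function, and of the sum of the two harmonic functions, to be convex up to constants, whatever the shape of the domain. That convexity replaces the ratio limit theorems of [10, 15].

We make the following assumptions.

**(H1)** *$\mu$ is a finitely supported probability measure on $\mathbb Z^2$ with nonzero mean, and the corresponding random walk is irreducible.*

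**(H2)** *$X\neq\mathbb R^2$ is an unbounded, connected and simply connected union of vertices, closed edges and closed unit squares of the lattice.*

We put $E=X\cap\mathbb Z^2$. The distance $d(x,y)$ is the length of a shortest path from $x$ to $y$ in $X$, and $B(x,r)$ is the closed Euclidean disc. The killed walk is a kernel $p$ on $E$ with two properties.

**(H3)** *We have $p(x,y)\le\mu(y-x)$. For some $R$, $p(x,y)=0$ when $d(x,y)>R$, and $p(x,y)=\mu(y-x)$ for all $y$ when $B(x,R)\subset X$.*

**(H4)** *There are $n_0$ and $c_0>0$ such that, whenever $x,y$ are the endpoints of an edge of $X$, $p^n(x,y)\ge c_0$ for some $n\le n_0$.*

For example, let $\mu$ charge the four unit vectors, and kill the walk when the segment joining two successive positions leaves $X$. Then (H3) and (H4) hold for every $X$.

Let $\varphi(a)=\sum_v\mu(v)e^{a\cdot v}$ and $D=\{\varphi\le1\}$. The set $D$ is compact and strictly convex, and $q(a)=\nabla\varphi(a)/|\nabla\varphi(a)|$ maps $\partial D$ homeomorphically onto the unit circle [8]. For $a\in\partial D$, the twisted walk $S^a$ has step law $\mu(v)e^{a\cdot v}$. We set
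$$p_a(x,y)=p(x,y)e^{a\cdot(y-x)},\qquad k_a(x)=e^{a\cdot x}\,\mathbb P_x(\text{the chain }p_a\text{ is never killed}).\tag{1.1}$$

To describe the boundary, fix $\omega\notin X$ and write $B_r=B(\omega,r)$. Since $X$ is simply connected, $\arg(z-\omega)$ has a continuous determination $\theta:X\to\mathbb R$. An *end* $\mathfrak e$ is a decreasing family of unbounded components $X_r(\mathfrak e)$ of $X\setminus B_r$.

A real number $\alpha$ is a *free angle* of $\mathfrak e$ if, for some $\varepsilon,r>0$, the sector
$$\{\omega+se^{i\beta}:s>r,\ |\beta-\alpha|<\varepsilon\}$$
lies in $X_r(\mathfrak e)$ and $\theta=\beta$ on it. The free angles form an open interval $I(\mathfrak e)$ of length at most $2\pi$, possibly empty (Corollary 3.1). The set $\partial_\infty X$ has two kinds of points.

- An end $\mathfrak e$ with $I(\mathfrak e)=\varnothing$ is one point. A sequence converges to it if it eventually lies in each $X_r(\mathfrak e)$.
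- Any other end gives the points $(\mathfrak e,\alpha)$ with $\alpha\in\overline{I(\mathfrak e)}$. A sequence $z_n$ converges to $(\mathfrak e,\alpha)$ if it eventually lies in each $X_r(\mathfrak e)$ and the point of $\overline{I(\mathfrak e)}$ nearest to $\theta(z_n)$ tends to $\alpha$.

Every sequence tending to infinity has a subsequence converging to a point of $\partial_\infty X$. For a positive superharmonic function $f$, the *$f$-process* is the chain with kernel $p(x,y)f(y)/f(x)$.

**Theorem 1.** *Assume (H1)–(H4). For every $\xi\in\partial_\infty X$ there is exactly one minimal harmonic function $h_\xi$ with $h_\xi(o)=1$ whose process converges to $\xi$. For every sequence $z_n\in E$ converging to $\xi$,*
$$\lim_n G(x,z_n)/G(o,z_n)=h_\xi(x),\qquad x\in E.$$
*If $\xi=(\mathfrak e,\alpha)$ with $\alpha\in I(\mathfrak e)$, then $h_\xi=k_a/k_a(o)$, where $q(a)=e^{i\alpha}$.*

Unlike [15], we require bounded jumps; in a general domain, long jumps could cross the obstacles. The mass of $\mu$ and its drift enter only through the inequality $\min\varphi<1$. The theorem therefore applies also to $t$-harmonic functions, for every $t>\min\varphi$.

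**Corollary 1.1.** *Assume (H1)–(H4).*

*(1) The map $\xi\mapsto h_\xi$ is a bijection from $\partial_\infty X$ onto the Martin boundary, and every point of the Martin boundary is minimal.*

*(2) A sequence $z_n\to\infty$ converges in the Martin compactification if and only if the shortest paths from $o$ to $z_n$ converge locally uniformly. Two sequences have the same limit if and only if these paths do. Thus the Martin compactification is the visual compactification of $(X,d)$.*

The quadrant has one end, with $I=\,]0,\pi/2[$, and we recover the compactification of [15] for bounded jumps. For the slit plane or the exterior of a parabola, $I$ has length $2\pi$, and its endpoints give two harmonic functions with the same direction. A one-ended domain containing no sector, such as the inside of a parabola or an infinite spiral, carries exactly one positive harmonic function up to a factor.

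Our second result concerns reflected walks. No homogeneity of the reflection is required.

**Theorem 2.** *Let $p$ satisfy (H1)–(H4). Let $\tilde p\ge p$ be a substochastic kernel on $E$ with finite Green function $\tilde G$, such that $\tilde p(x,y)=0$ when $d(x,y)>R$. Then the functions*
$$\tilde h_\xi=h_\xi+\tilde G(\tilde p-p)h_\xi,$$
*for those $\xi\in\partial_\infty X$ for which they are finite, are pairwise nonproportional minimal harmonic functions of $\tilde p$. Up to factors, $\tilde p$ has at most two further minimal harmonic functions for each end of $X$.*

For $\tilde p$ the full Martin boundary can contain nonminimal points, already in the quadrant [14].

Section 2 outlines the argument. Section 3 collects basic estimates and plane topology, and Section 4 deals with the functions $k_a$. In Section 5 we locate the limits of the Martin kernel. The convexity estimate is proved in Section 6 and applied in Section 7. Sections 8 and 9 prove the two theorems.

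## 2. Convexity and energy: A sketch of proofs

(1) Exponential estimates show that every limit of $K(\cdot,z_n)$ along $z_n\to\xi$ is a mixture of minimal functions whose processes converge to $\xi$. It remains to prove that there cannot be two such functions $h_1,h_2$.

(2) Put $u=h_1+h_2$ and $\chi=h_1/u$. The function $\chi$ has finite Dirichlet energy for the weight $m=G(o,\cdot)u$. It tends to $1$ along the $h_1$-process and to $0$ along the $h_2$-process. Let $x_1,x_2$ be the points where the two processes reach the level $u=e^k$. We want to join them by a path on which $m$ is not small.

(3) The shortest path from $x_1$ to $x_2$ has this property. On it, $u$ and $G(o,\cdot)$ are bounded below, up to a constant, by their smaller value at the endpoints. For $G(o,\cdot)$ there is in addition a Gaussian gain in the middle of the path. Since $m$ is bounded, the gain gives $|x_1-x_2|\le C\sqrt{k\log k}$.

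(4) It follows that $m$ is typically at least of order $(k\log k)^{-1/2}$ at $x_1$ and $x_2$. The energy is then at least a multiple of $\sum_k1/(k\log k)=\infty$, a contradiction.

Step (4) is an extremal length argument in the sense of Duffin [5]. Step (3) is a substitute for the log-concavity that Brascamp and Lieb [3] established for Brownian motion in convex sets. The twisted walks and the functions $k_a$ come from [19, 15].

## 3. Preliminary results

### 3.1. Harnack inequality and Green function

Let $a_0$ minimize $\varphi$. Replace $\mu(v)$ by $\mu(v)e^{a_0\cdot v}$ and $p(x,y)$ by $p(x,y)e^{a_0\cdot(y-x)}$. This multiplies all Martin kernels by one fixed function and leaves the associated processes unchanged. In Sections 3–8 we may therefore assume that
$$\rho:=\varphi(0)<1.$$
Then $0$ is interior to $D$, and all row and column sums of $p$ are at most $\rho$.

We enlarge $R$ so that it bounds the jumps of $\mu$. By irreducibility, the differences of points of $\operatorname{supp}\mu$ generate a subgroup of finite index, and we also require every point of $\mathbb Z^2$ to be within distance $R$ of it. The transposed kernel $p(y,x)$ satisfies the same assumptions, with $\mu(-\,\cdot)$ and $2R$.

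The letters $c,C$ denote positive constants that do not depend on the points or scales under consideration. By (H4), every nonnegative superharmonic function $f$ of $p$, or of its transpose, satisfies the Harnack inequality
$$f(x)\ge e^{-Cd(x,y)}f(y).\tag{3.1}$$
Moreover,
$$e^{-Cd(x,y)}\le G(x,y)\le Ce^{-cd(x,y)},\qquad G(x,y)\le Ce^{-a\cdot(y-x)}\quad(a\in D).\tag{3.2}$$
The lower bound follows from (3.1). The first upper bound holds because at least $d(x,y)/R$ steps are needed. For the second, $p_a$ is substochastic, so its Green function at $(x,y)$ is at most $G(y,y)\le1/(1-\rho)$.

We regard a trajectory as a polygonal curve in $X$, by joining successive positions with shortest paths.

### 3.2. Geometry of the domain

Simple connectivity is used in the following form.

**(W)** *A point around which a loop in $X$ has nonzero winding number belongs to $X$.*

The map $L(z)=\log|z-\omega|+i\theta(z)$ is a homeomorphism of $X$ onto its image, so (W) also holds for $L(X)$.

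**Lemma 3.1.** *Let $c_1,c_2$ be disjoint simple polygonal curves in $X$ that start on $\partial B_r$, then stay outside $B_r$, and tend to the same end. Every point of the half-plane $\{\operatorname{Re}w>\log r\}$ that lies between $L(c_1)$ and $L(c_2)$ and has a large enough real part belongs to $L(X)$.*

*Proof.* Join the starting points by a path in $X$, contained in some $B_{r_0}$. Let $w$ lie between the curves, with $\log s:=\operatorname{Re}w>\log r_0$. Follow both curves until they have left $B_s$ for good, and join the points reached by a path in $X\setminus B_s$. The vertical line through $w$ meets the image of this loop only along $L(c_1)$ and $L(c_2)$. Since $w$ is above one of them and below the other, the winding number is $\pm1$. ∎

**Corollary 3.1.** *If two polygonal curves in $X$ tend to the end $\mathfrak e$, and $\theta$ tends along them to limits $\alpha<\alpha'$, then $]\alpha,\alpha'[\,\subset I(\mathfrak e)$. In particular $I(\mathfrak e)$ is an interval, and the two curves converge to different points of $\partial_\infty X$.*

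*Proof.* Apply Lemma 3.1 to simple subcurves. It shows that the far part of each closed sector with angles in $]\alpha,\alpha'[$ lies in $X$, with the required values of $\theta$. A path joining the two curves in $X_r(\mathfrak e)$ crosses this sector, so the sector belongs to $\mathfrak e$. ∎

A *neighborhood* of $(\mathfrak e,\alpha)$ is a set
$$\{z\in X_r(\mathfrak e):\alpha'\le\theta(z)\le\alpha''\},\qquad \alpha'<\alpha<\alpha''.$$
Here each of $\alpha',\alpha''$ is either infinite or a free angle, and $r$ is so large that the corresponding rays outside $B_r$ lie in $X_r(\mathfrak e)$. If $I(\mathfrak e)=\varnothing$, the neighborhoods are the sets $X_r(\mathfrak e)$.

A sequence converges to $\xi$ exactly when it eventually lies in each neighborhood of $\xi$, and distinct points have disjoint neighborhoods. Neighborhoods are path connected, because an excursion beyond a bounding ray can be replaced by a segment of that ray.

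**Lemma 3.2.** *Let $c:\mathbb R\to X$ be a polygonal curve whose two halves converge to $\xi$. There are loops $\ell_j$ in $X$, coinciding with $c$ inside any given compact set for large $j$, with the following property. Every curve in $X$ converging to a point $\xi'\ne\xi$ has a tail on which the winding numbers of all $\ell_j$ with large $j$ vanish.*

*Proof.* Take a decreasing basis $N_j$ of neighborhoods of $\xi$. Choose $t_j$ with $c(s)\in N_j$ for $|s|\ge t_j$, and close $c[-t_j,t_j]$ by a path in $N_j$. Let $N,N'$ be disjoint neighborhoods of $\xi,\xi'$. For large $j$, the loops lie in the union of $N$ and a fixed compact set. A far tail of the other curve is connected and unbounded, and it misses this union. ∎

Shortest paths in $X$ are polygonal. By (W), a simple closed polygon in $X$ bounds a region contained in $X$. If a shortest path runs along this polygon, the interior angle at each of its corners exceeds $\pi$, for otherwise it could be shortened. Since a polygon has at least three convex corners, shortest paths are unique.

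**Lemma 3.3.** *Let $z$ be interior to a straight piece of a shortest path $\sigma$, and let $H$ be an open half-plane bounded by the line of that piece. A polygonal path in $X$ that starts at $z$ and then stays in $H$ does not return to $\sigma$.*

*Proof.* Otherwise there is a simple such path $\lambda$ that first returns to $\sigma$ at its endpoint $y$. Together with $\sigma[z,y]$ it forms a simple closed polygon, all of whose convex corners lie on $\lambda$. Hence $\sigma[z,y]$ lies in the convex hull of $\lambda$. This hull meets $\partial H$ only at $z$, whereas $\sigma[z,y]$ begins along $\partial H$. ∎

## 4. Harmonic functions

We use the following standard facts [21, Chapter IV].

- Every positive harmonic function is a mixture of minimal ones, and its process is the corresponding mixture of their processes.
- Every minimal harmonic function is proportional to a limit of Martin kernels.
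- A positive harmonic function $h$ is minimal if and only if shift-invariant events are trivial for the $h$-process.

If $h,h'$ are minimal and not proportional, then
$$h'/h\to0\quad\text{almost surely along the $h$-process.}\tag{4.1}$$
Indeed, the martingale $h'/h$ converges to a constant $\kappa$, and Fatou's lemma gives $h'\ge\kappa h$, so that $\kappa=0$. The expected number of visits to $x$ of the $h$-process started at $o$ is $G(o,x)h(x)/h(o)$.

**Proposition 4.1.** *Let $a\in\partial D$ and $k_a\ne0$. Then $k_a$ is a minimal harmonic function. The law of its process is absolutely continuous with respect to that of $S^a$, and this process converges to a point $\xi(a)\in\partial_\infty X$. The map $a\mapsto\xi(a)$ is injective. If $\alpha\in I(\mathfrak e)$ and $q(a)=e^{i\alpha}$, then $k_a\neq0$ and $\xi(a)=(\mathfrak e,\alpha)$.*

*Proof.* The $k_a$-process is the chain $p_a$ conditioned to survive, and $p_a$ is dominated by the kernel of $S^a$. This gives absolute continuity. Invariant events of $S^a$ are trivial by the Hewitt–Savage law, so $k_a$ is minimal.

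By the law of large numbers the process has asymptotic direction $q(a)$. Hence it tends to an end and $\theta$ converges along it, and both limits are deterministic. Injectivity follows from Corollary 3.1.

Finally, let $\alpha$ be a free angle. Started deep inside a sector around $\alpha$, the walk $S^a$ stays in it, at distance more than $R$ from its boundary, with positive probability. ∎

**Lemma 4.1.** *Two independent copies of $S^a$, with arbitrary starting points, almost surely come within distance $R$ of each other.*

*Proof.* Their difference is a symmetric planar walk with bounded jumps. It is recurrent [20] on a coset of the subgroup considered in Section 3.1. ∎

The next inequality is classical in Martin boundary theory.

**Lemma 4.2.** *Let $h$ be positive harmonic with $h(o)=1$, and let $\gamma$ be the $h$-process started at $o$. Then $\mathbb P(\sup_nK(x,\gamma(n))>\lambda)\le h(x)/\lambda$.*

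*Proof.* Let $A$ be a finite set on which $G(x,\cdot)>\lambda G(o,\cdot)$. For $y\in A$, let $Q(y)$ be $h(y)$ times the probability that the $h$-process from $y$ never returns to $A$. Decomposing at the last visit to $A$ gives
$$h(x)\ge\sum_{y\in A}G(x,y)Q(y)\ge\lambda\sum_{y\in A}G(o,y)Q(y)=\lambda\,\mathbb P(\gamma\text{ visits }A).$$
Let $A$ increase to the set where $K(x,\cdot)>\lambda$. ∎

## 5. Limits of the Martin kernel

**Proposition 5.1.** *If $z_n\to\xi$ and $K(\cdot,z_n)\to h$ pointwise, then $h$ is harmonic and the $h$-process converges almost surely to $\xi$.*

*Proof.* The limit is harmonic because the jumps are bounded. If every trajectory from $x$ to $z_n$ visits a set $F$, a decomposition at the last visit to $F$ gives
$$K(x,z_n)\le\sup_{y\in F}K(x,y).\tag{5.1}$$
We show that $\sum G(o,x)h(x)$ is finite over the complement of any neighborhood of $\xi$. The $h$-process then visits that complement finitely often.

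Let $\mathfrak e$ be the end of $\xi$. For $x\notin X_r(\mathfrak e)$, we apply (5.1) with $F=E\cap B_{r+R}$. By (3.2), both $h(x)$ and $G(o,x)$ are at most $Ce^{-c|x|}$, so the sum over these $x$ converges.

Now let $\xi=(\mathfrak e,\alpha)$, and let $\alpha'<\alpha$ be a free angle. Choose free angles $\beta,\beta'$ with $\alpha'<\beta<\beta'<\alpha$, and let $q(a)=e^{i\beta}$. By Proposition 4.1, Lemma 4.2 and a union bound over $x$, there is a trajectory $\gamma$ of the $k_a$-process that converges to $(\mathfrak e,\beta)$ and satisfies
$$\sup_nK(x,\gamma(n))\le C(1+|x|)^3e^{a\cdot x}\qquad\text{for all }x\in E.$$

Let $\theta(x)<\alpha'$, and take $n$ so large that $\theta(z_n)>\beta'$. A curve in $X$ from $x$ to $z_n$ either enters a fixed large disc, or crosses the sector $\alpha'\le\theta\le\beta'$ outside that disc. In the second case it meets $\gamma$. So (5.1) applies with $F=\{y:d(y,\gamma)\le R'\}$ for a fixed $R'$. By (3.1) in the second variable,
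$$h(x)\le C(1+|x|)^3e^{a\cdot x}.$$

For large $|x|$, the direction of such a point $x$ stays outside a neighborhood of $q(a)$, because $\theta$ is close to $\beta$ in those directions. Thus $\max_{b\in D}b\cdot x\ge a\cdot x+c|x|$, and (3.2) gives
$$G(o,x)h(x)\le C(1+|x|)^3e^{-c|x|}.$$
This is summable. Free angles above $\alpha$ are treated in the same way. ∎

## 6. Approximate convexity of level sets

**Proposition 6.1.** *There are constants $c,C,\delta_0>0$ with the following property. Let $\sigma$ be the shortest path between distinct points $x_1,x_2\in E$, and let $x\in E$ satisfy $d(x,\sigma)\le2$.*

*(a) If $t\ge1$, $d(o,x_i)\le t$ for $i=1,2$, and $0\le\delta\le\delta_0$, then*
$$G(o,x)\ge c\,e^{-C\delta^2t}\min_{i=1,2}e^{\delta|x-x_i|}G(o,x_i).\tag{6.1}$$

*(b) Let $h_1,h_2$ be minimal harmonic functions whose processes converge to the same point $\xi$. If $\xi=\xi(a)$ for some $a$, suppose that $h_1$ is proportional to $k_a$. Then*
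$$h_1(x)+h_2(x)\ge c\min_{i=1,2}h_i(x_i).\tag{6.2}$$

We first construct the barriers used in the proof. Let $z$ be interior to a straight piece of $\sigma$, with unit tangent $e$, and let $\nu$ be one of the two unit normals. Put $H=\{y:\nu\cdot(y-z)>0\}$. Let $V\subset H$ be the set of endpoints of polygonal paths in $X$ that start at $z$ and then stay in $H$. By Lemma 3.3, $x_1,x_2\notin V$.

Let $a$ be the point of $\partial D$ on the half-line $\mathbb R_+\nu$, and let $v=\nabla\varphi(a)$ be the drift of $S^a$. By convexity $a\cdot v\ge\varphi(a)-\varphi(0)=1-\rho$, so $\nu\cdot v\ge c$. Hence the vector $\tau$ defined by $\tau\cdot v=0$ and $\tau\cdot e=1$ is bounded, uniformly in $\nu$.

Fix $\delta_0$ with $\rho':=\rho e^{2\delta_0R}<1$. For $i=1,2$, choose $\delta_i=\pm\delta$ such that $\delta_i\,e\cdot(x_i-z)\le0$, and put $a_i=a+\delta_i\tau$. Since $\tau$ is tangent to $\partial D$ at $a$, we have $1\le\varphi(a_i)\le e^{C\delta^2}$. Define
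$$\beta_i(y)=\exp\bigl(\delta_i\,e\cdot(y-z)-\delta_0|\nu\cdot(y-z)|\bigr),\qquad b_i(y)=\mathbf 1_V(y)\,e^{a_i\cdot(y-z)}+M\beta_i(y).$$

**Lemma 6.1.** *For a sufficiently large constant $M$,*
$$pb_i\le e^{C\delta^2}b_i\quad\text{on }E,\qquad b_i(x_i)\le Me^{-\delta|x_i-z|}.$$

*Proof.* The function $\log\beta_i$ is $2\delta_0$-Lipschitz, so $p\beta_i\le\rho'\beta_i$.

Let $g_i$ be the first term of $b_i$. On $V$ we have $pg_i\le\varphi(a_i)g_i$. If $y\notin V$ and $pg_i(y)>0$, then a path of length at most $R$ joins $y$ to $V$ in $X$, and this path must leave $H$. So $y$ is within distance $R$ of $\partial H$. Since $a_i\cdot e=\delta_i$, we have $pg_i(y)\le C\beta_i(y)$ at such points.

The first assertion follows once $M(1-\rho')\ge C$. The second holds because $x_i\notin V$ and $\delta\le\delta_0$. ∎

*Proof of Proposition 6.1.* By transposition, it suffices to prove (a) for $G(\cdot,o)$. In case (a), let $f_1=f_2=G(\cdot,o)$. In case (b), let $f_i=h_i$ and $\delta=0$. Put $f=f_1+f_2$, and choose $z$ as above with $d(x,z)\le3$.

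*Step 1: two trajectories.* Let $\gamma_i$ be the $f_i$-process started at $x_i$. In case (a) it dies at $o$. By (3.2), it lives at least $n$ steps with probability
$$\sum_{l\ge n}p^l(x_i,o)/G(x_i,o)\le C\rho^ne^{Ct}.$$
So it dies within $C_1t$ steps with probability at least $9/10$.

By Lemma 6.1, $e^{-C\delta^2n}(b_i/f_i)(\gamma_i(n))$ is a nonnegative supermartingale. It exceeds ten times its initial value with probability at most $1/10$. There are two indices $i$ and two normals $\nu$, so the total probability of all these exceptional events is at most $6/10$.

We can therefore fix realizations of $\gamma_1,\gamma_2$ such that, for both normals and every point $y$ visited by $\gamma_i$,
$$f(y)\ge\Lambda\,b_i(y),\qquad\text{where }\ \Lambda=c\,e^{-C\delta^2t}\min_{j=1,2}e^{\delta|x_j-z|}f_j(x_j).\tag{6.3}$$
In case (a) we also require that both have at most $C_1t$ steps. In case (b) we require that both converge to $\xi$. If $\xi=\xi(a)$ for one of the two normals, we require in addition that $S^a$, from any starting point, almost surely comes within distance $R$ of $\gamma_1$. Almost every $\gamma_1$ has this property, by Proposition 4.1, Lemma 4.1 and Fubini's theorem.

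Let $\Gamma$ be the union of the two curves. We have to prove that $f(x)\ge ce^{-C\delta^2t}\Lambda$.

Choose a constant $R_1>4R$ such that, for any $\nu$ and any starting point $z'$ with $\nu\cdot(z'-z)\ge R_1$, the event
$$A=\{\nu\cdot(S^a(n)-z)\ge4R+cn\text{ for all }n\ge0\}$$
has probability at least $3/4$. This is possible because $\nu\cdot v\ge c$ and the jumps are bounded.

If $d(z,\Gamma)\le R_1+2+2R$, the conclusion follows from (6.3), (3.1) and the bound $b_i\ge M\beta_i$. We assume from now on that $d(z,\Gamma)>R_1+2+2R$.

*Step 2: the enclosed side.* In case (a), the curves $\gamma_1,\sigma,\gamma_2$ form a loop. In case (b), they form a two-sided curve, which we close by the loops $\ell_j$ of Lemma 3.2.

The winding number changes by one across $\sigma$ at $z$. Hence we can choose $\nu$ so that it is nonzero at the points of $H$ near $z$. In case (b) this holds along a subsequence of the loops, and we keep only that subsequence.

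Consider a polygonal path that starts at $z$, then stays in $H$, and does not meet $\Gamma$ before its endpoint. Until it meets the loop, the winding number along it is nonzero, so by (W) it lies in $X$. By Lemma 3.3 it cannot reach $\sigma$. In case (b) it misses the closing arc of $\ell_j$ for large $j$. We have shown:

$(*)$ *Such a path lies in $V\cup\{z\}$, and the winding number is nonzero at its interior points (for all large $j$, in case (b)).*

*Step 3: the twisted walk.* Take a lattice point $z'$ with $\nu\cdot(z'-z)\ge R_1$ and $|z'-z|\le R_1+2$. By $(*)$ and the assumption on $d(z,\Gamma)$, the segment $[z,z']$ and the disc $B(z',2R)$ miss $\Gamma$. Start $S=S^a$ at $z'$, and let $T$ be the first time at which $B(S(n),2R)$ meets $\Gamma$.

On $A$, property $(*)$ shows by induction that $B(S(n),2R)\subset V$ for all $n<T$. Up to time $T$, the walk $S$ thus moves according to $p_a$. Since $f$ is superharmonic,
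$$f(z')\ge\mathbb E\bigl[e^{-a\cdot(S(T)-z')}f(S(T));\ A,\ T<\infty\bigr].\tag{6.4}$$

On $A\cap\{T<\infty\}$, the segment from $S(T)$ to the nearest point of $\Gamma$ lies in $V$, at distance at least $2R$ from $\partial H$. So for some $i$ the trajectory $\gamma_i$ visits a point $y\in V$ with $d(S(T),y)\le3R$. By (3.1) and (6.3), $f(S(T))\ge c\Lambda e^{a_i\cdot(S(T)-z)}$. Substituting in (6.4) and using (3.1) once more, we get
$$f(x)\ge cf(z')\ge c\Lambda\,\mathbb E\bigl[e^{-\delta|\tau\cdot(S(T)-z)|};\ A,\ T<\infty\bigr].\tag{6.5}$$

*Step 4: case (a).* The loop lies in $B(z,Ct)$, and so does every point with nonzero winding number. Hence $T\le C_2t$ on $A$. Since $\tau\cdot S(n)$ is a martingale with bounded increments,
$$\max_{n\le C_2t}|\tau\cdot(S(n)-z)|\le C\sqrt t$$
with probability at least $3/4$. The expectation in (6.5) is therefore at least $\frac12e^{-C\delta\sqrt t}\ge ce^{-C\delta^2t}$.

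*Step 5: case (b).* Here $\delta=0$, and it suffices to show that $\mathbb P(A,T=\infty)=0$. Suppose otherwise. On this event $S$ is a surviving trajectory of $p_a$, so $k_a\ne0$ and $S$ converges to $\xi(a)$. By $(*)$, each of its points has nonzero winding number for all large $j$. Lemma 3.2 gives $\xi(a)=\xi$. By the choice of $\gamma_1$, the walk $S$ then comes within distance $R$ of $\gamma_1$, which contradicts $T=\infty$. ∎

## 7. Uniqueness of the minimal harmonic function

**Proposition 7.1.** *For each $\xi\in\partial_\infty X$ there is, up to a factor, at most one minimal harmonic function whose process converges to $\xi$.*

Suppose that there are two such functions $h_1,h_2$, normalized by $h_i(o)=1/2$. By Proposition 4.1, $\xi=\xi(a)$ for at most one $a$, so we may choose the pair to satisfy the hypothesis of Proposition 6.1(b). Put
$$u=h_1+h_2,\qquad\chi=h_1/u,\qquad g=G(o,\cdot),\qquad m=gu.$$
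The $h_i$-process from $o$ visits $x$ at most $2m(x)$ times on average.

**Lemma 7.1.** *For every $\lambda>0$,*
$$\sum_{x:\,u(x)\ge\lambda}g(x)\le C/\lambda.\tag{7.1}$$
*In particular $m$ is bounded. Moreover, summing over the oriented edges $(x,y)$ of $X$,*
$$\sum_{(x,y)}m(x)\bigl(\chi(x)-\chi(y)\bigr)^2<\infty.\tag{7.2}$$

*Proof.* The killed walk from $o$ reaches $\{u\ge\lambda\}$ with probability at most $1/\lambda$. Its expected remaining lifetime is at most $1/(1-\rho)$. This proves (7.1).

Along the $u$-process, $\chi$ is a martingale with values in $[0,1]$. Hence
$$\sum_{x,y}g(x)p(x,y)u(y)\bigl(\chi(y)-\chi(x)\bigr)^2\le1.$$
By (H4), the endpoints of each edge are joined by at most $n_0$ jumps whose probabilities are bounded below. Inequality (7.2) now follows from (3.1) and the Cauchy–Schwarz inequality. ∎

**Lemma 7.2.** *There are constants $C,\varepsilon>0$ such that the following holds for all large integers $t$, with $\eta_t=\varepsilon/\sqrt{t\log t}$. For at least $t/2$ integers $k\in[t,2t[$, there are points $x_1,x_2\in E$ with*
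$$d(o,x_i)\le Ct,\qquad e^k\le u(x_i)\le Ce^k,\qquad h_i(x_i)\ge\tfrac34u(x_i),\qquad m(x_i)\ge\eta_t.\tag{7.3}$$

*Proof.* Let $\gamma_i$ be independent $h_i$-processes started at $o$. Let $x_i(k)$ be the first point of $\gamma_i$ at which $u\ge e^k$. By (3.1), $u(x_i(k))\le Ce^k$. In particular, a given point equals $x_i(k)$ for a bounded number of values of $k$.

Put $n_t=C_3t$ for a large integer $C_3$. The following three events have probability tending to $1$ as $t\to\infty$.

- *The process $\gamma_i$ reaches the level $e^{2t}$ by time $n_t$.* Indeed, $\mathbb E[1/u(\gamma_i(n))]\le\mathbb E[1/h_i(\gamma_i(n))]\le2\rho^n$.
- *We have $h_i\ge\frac34u$ at $x_i(k)$ for all $k\ge t$.* This follows from (4.1).
- *We have $m\ge t^{-3}$ along $\gamma_i[0,n_t]$.* Only $O(t^2)$ points can be reached, and each point with $m<t^{-3}$ is visited with probability at most $2t^{-3}$.

Assume that these events occur, and let $k\in[t,2t[$. On the shortest path between $x_1(k)$ and $x_2(k)$, take a point equidistant from them in the Euclidean metric. Let $x$ be a vertex within inner distance $2$ of it, and put $w=|x_1(k)-x_2(k)|$. By (6.2) and (6.1),
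$$u(x)\ge ce^k,\qquad g(x)\ge c\,e^{-C\delta^2t+\delta w/2}\,t^{-3}e^{-k}.$$
Since $m(x)\le C$, the choice $\delta=\sqrt{(\log t)/t}$ gives
$$w\le w_t:=C_4\sqrt{t\log t}.$$

Thus $x_1(k)$ is within Euclidean distance $w_t$ of $\gamma_2[0,n_t]$. At most $Ctw_t$ lattice points are that close to a trajectory of $n_t$ bounded steps. By independence, $\gamma_1$ makes on average at most $Ctw_t\eta_t\le C\varepsilon t$ visits to those among them where $m<\eta_t$. The same holds with the indices exchanged.

For small $\varepsilon$, Markov's inequality gives a realization in which the three events occur and $\min_im(x_i(k))<\eta_t$ for at most $t/2$ values of $k$. ∎

*Proof of Proposition 7.1.* Let $t=2^j$ be large, and let $k,x_1,x_2$ be as in Lemma 7.2. There is a simple path $\pi_k$ from $x_1$ to $x_2$ along the edges of $X$ that stays within inner distance $2$ of the shortest path. By (7.3) and Proposition 6.1 with $\delta=0$,
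$$u\ge ce^k\quad\text{and}\quad g\ge c\,\eta_te^{-k}\qquad\text{on }\pi_k.\tag{7.4}$$
By (7.1), $\pi_k$ has at most $C/\eta_t$ vertices. Since $\chi(x_1)-\chi(x_2)\ge1/2$, the Cauchy–Schwarz inequality gives
$$\sum_{(x,y)\in\pi_k}\eta_t\bigl(\chi(x)-\chi(y)\bigr)^2\ge c\,\eta_t^2.\tag{7.5}$$

The paths $\pi_k$ may overlap. Write $t(k)$ for the power of $2$ with $k\in[t,2t[$. By (7.4), for every vertex $x$,
$$\sum_{k:\,x\in\pi_k}\eta_{t(k)}\le Cg(x)\sum_{k:\,e^k\le Cu(x)}e^k\le Cm(x).$$
Summing (7.5) over the selected values of $k$, we find that the series (7.2) is at least
$$c\sum_{j\ge j_0}2^j\eta_{2^j}^2=c'\sum_{j\ge j_0}\frac1j=\infty.$$
This contradicts Lemma 7.1. ∎

## 8. Proof of Theorem 1

Let $z_n\to\xi$; every point of $\partial_\infty X$ is the limit of such a sequence in $E$. By (3.1), the functions $K(\cdot,z_n)$ have limit points. Let $h$ be one of them. By Proposition 5.1, the $h$-process converges to $\xi$. Hence the same is true for almost every minimal function in the integral representation of $h$.

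By Proposition 7.1, there is only one such normalized minimal function, which we call $h_\xi$. Therefore $h=h_\xi$, and the whole sequence $K(\cdot,z_n)$ converges. The last assertion of the theorem follows from Proposition 4.1. ∎

*Proof of Corollary 1.1.* The functions $h_\xi$ are distinct, because their processes have distinct limits. Every sequence tending to infinity has a subsequence converging in $\partial_\infty X$. This proves (1), and it shows that Martin convergence is equivalent to convergence in $\partial_\infty X$.

Call a *ray* an infinite path from $o$ all of whose finite pieces are shortest paths. By the Arzelà–Ascoli theorem, (2) follows from two claims.

*Claim 1: if $z_n\to\xi$, every limit of the shortest paths $\sigma_n$ from $o$ to $z_n$ is a ray converging to $\xi$.*

It suffices to show that, for large $n$, the points $y\in\sigma_n$ outside a given neighborhood of $\xi$ form a bounded set, uniformly in $n$. If $y\notin X_r(\mathfrak e)$, then $\sigma_n$ meets $B_r$ at or after $y$, so $d(o,y)$ is bounded.

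Suppose next that $\xi=(\mathfrak e,\alpha)$ and $\theta(y)<\alpha'<\beta<\alpha$, with $\alpha',\beta$ free angles. After $y$, the path $\sigma_n$ meets either a fixed disc, which bounds $d(o,y)$ as before, or the half-line of angle $\beta$ at a point $y'$. In the second case $d(o,y')\le|y'-\omega|+C$. On the other hand, the direction of $y-\omega$ is bounded away from $e^{i\beta}$ when $|y|$ is large, so
$$d(o,y')=d(o,y)+d(y,y')\ge|y-\omega|+|y'-y|-C\ge|y'-\omega|+c|y-\omega|-C.$$
Hence $y$ is bounded. Angles above $\alpha$ are treated in the same way.

*Claim 2: two different rays do not converge to the same point $\xi$.*

Suppose that they do. Since shortest paths are unique, the rays are disjoint after their last common point $z_0$. Apply Lemma 3.2 to the curve $c$ formed by their parts beyond $z_0$. Near $z_0$, this curve separates two open sectors, and on one of them infinitely many of the loops have nonzero winding number.

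By (W), a half-line from $z_0$ into that sector stays in $X$ as long as it does not meet $c$. It cannot meet $c$, again by uniqueness of shortest paths. So it lies in $X$, and by Lemma 3.2 it converges to $\xi$. Two such half-lines with different directions contradict Corollary 3.1. ∎

## 9. Proof of Theorem 2

We return to the original normalization of $p$. The kernels $p$ and $\tilde p$ agree outside the boundary layer
$$\mathcal B=\{x\in E:B(x,R)\not\subset X\}.$$
Since $\tilde p\ge p$, the Harnack inequality (3.1) holds for $\tilde p$. Put $\Delta=\tilde p-p$.

For a nonnegative $p$-harmonic function $h$ and a nonnegative $\tilde p$-harmonic function $f$, define the monotone limits
$$\tilde h=\lim_n\tilde p^{\,n}h=h+\tilde G\Delta h,\qquad f^0=\lim_np^nf.$$
The function $f^0$ is $p$-harmonic, and $\widetilde{f^0}\le f$. If $\tilde h$ is finite, it is $\tilde p$-harmonic. The resolvent identity then gives $\tilde h=h+G\Delta\tilde h$, so $(\tilde h)^0=h$. In particular, the finite functions $\tilde h_\xi$ are pairwise nonproportional.

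They are also minimal. Let $f\le\tilde h_\xi$ be nonnegative and $\tilde p$-harmonic. Then $f^0=\kappa h_\xi$ and $(\tilde h_\xi-f)^0=(1-\kappa)h_\xi$ for some $\kappa$. Hence $f\ge\kappa\tilde h_\xi$ and $\tilde h_\xi-f\ge(1-\kappa)\tilde h_\xi$, so $f=\kappa\tilde h_\xi$.

Conversely, let $f$ be minimal for $\tilde p$, and suppose that its process visits $\mathcal B$ finitely often. From some starting point this process avoids $\mathcal B$ with positive probability, so $f^0\neq0$. By minimality $\widetilde{f^0}$ is a multiple of $f$, and applying the map $(\cdot)^0$ shows that it equals $f$. If $h\le f^0$ is nonnegative and $p$-harmonic, then $\tilde h$ is a multiple of $f$, and so $h$ is a multiple of $f^0$. Thus $f^0$ is minimal. By Corollary 1.1, $f$ is proportional to some $\tilde h_\xi$.

The process of a minimal function tends to a deterministic end, and it visits $\mathcal B$ infinitely often with probability $0$ or $1$. It remains to show that among three nonproportional minimal functions with the same end, one has a process that visits $\mathcal B$ finitely often.

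Take a typical trajectory of each. By (4.1) and the Harnack inequality, their far tails are at mutual inner distance greater than $R$. Extract from these tails simple curves that start on a common circle $\partial B_r$ and then stay outside it. Their images under $L$ are disjoint, so one of them lies between the other two. By Lemma 3.1, the far part of the region between the outer two belongs to $L(X)$.

The corresponding middle trajectory does not meet the outer curves, so its image eventually stays in this region. Let $x$ be a late point of it. A straight segment from $x$ remains in $X$ until it reaches one of the outer curves, and this cannot happen within length $R$. Hence $B(x,R)\subset X$, that is, $x\notin\mathcal B$. ∎
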